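\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\Em}{\mathbb E_\mu}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}

\title{Random splitting of fluid models:\\ Anomalous dissipation and energy cascade}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the zeroth law of turbulence for a random splitting of the three-dimensional Navier-Stokes equations. The nonlinearity is decomposed into planar rotations, each conserving energy and volume, which are followed for exponentially distributed times. For every mean step size, however small, and every white in time forcing of finitely many modes, the stationary measures have energy bounded uniformly in the viscosity. They carry the injected power through an inertial range whose length diverges as the viscosity vanishes. For a constant step we bound the energy spectrum above and below by $k^{-2}$, up to a logarithm. The step may also shrink with the wavenumber at any power rate slower than Kolmogorov's turnover time, and the upper bounds then approach $k^{-5/3}$. In the limit we obtain finite energy steady states of the forced model with no viscosity.
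\end{abstract}

\maketitle

\section{Introduction}

This paper is about the flow of energy from large to small scales in a fluid model held out of equilibrium. The reference system is the incompressible Navier-Stokes equations on the torus $\mathbb T^3$,
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u=-\nabla p+\nu\Delta u+\sum_i\sigma_i(x)\dot W_i(t),\qquad \nabla\cdot u=0,
\end{equation}
where the $W_i$ are independent Brownian motions and the $\sigma_i$ are finitely many divergence free trigonometric polynomials. The forcing supplies energy at the mean rate $\eps=\frac12\sum_i\|\sigma_i\|_{L^2}^2$, so a steady state in energy balance has $\nu\EE\|\nabla u\|_{L^2}^2=\eps$. The \emph{zeroth law of turbulence} asserts that $\EE\|u\|_{L^2}^2$ nevertheless stays bounded as $\nu\to0$ \cite{Frisch}. The nonlinearity must then pass all the injected power to ever smaller scales. We know of no proof for \eqref{NS}. Already the bound $o(1/\nu)$ would imply Kolmogorov's $4/5$ law \cite{BCPW}.

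Cascades have been established for linear models \cite{MSV,BBPS} and for dyadic models \cite{CF,FGV,BFM}, which have one variable per octave and do not preserve phase space volume. Anomalous dissipation is also known for Navier-Stokes solutions driven by specially constructed forces that vary with $\nu$ \cite{BDL,Ch,HPZZ}, and for fluid equations stirred by an external transport noise \cite{Ag,GLP}.

Agazzi, Mattingly and Melikechi \cite{AMM} proposed \emph{random splitting} as a way to study such steady states. The nonlinearity is written as a sum of simple conservative vector fields, and each is followed for a random time of mean $h$. They proved unique ergodicity, and convergence as $h\to0$, for Lorenz-96 and for Galerkin approximations in two dimensions. Positive Lyapunov exponents were obtained in \cite{AMM2}, and Herzog and Mattingly \cite{HM} constructed steady states when only a few modes are damped; see \cite{BL,BBCL} for the corresponding unsplit problem. These results hold at a fixed truncation. They do not address the limit of vanishing viscosity and infinitely many modes, which is where a cascade takes place.

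We treat that limit for a random splitting of \eqref{NS} with the following properties.
\begin{enumerate}
\item It contains every interaction of the Navier-Stokes nonlinearity, and it returns the Galerkin equations as $h\to0$.
\item Each building block conserves energy and volume. Equipartition is therefore invariant, and no direction of transfer is imposed.
\item There is no external stirring field. The agitation is made of the flow's own interactions and does not depend on $\nu$.
\end{enumerate}

\subsection{A class of stochastic models}

Write $u_f=\la u,f\ra$ and $b(u,v,w)=-\la(u\cdot\nabla)v,w\ra$. Our building blocks are the rotations
\begin{equation}\label{V}
V_{e,f,g}(u)=b(e,f,g)\,u_e\,(u_fg-u_gf),
\end{equation}
where $e$ is a plane wave and $e,f,g$ are orthonormal. They have the same form as the blocks used for Lorenz-96 in \cite{AMM}. We group the wavenumbers into shells of radii $K_n=\Lambda^n$ and draw each of $f$ and $g$ at random from one shell. A rotation whose lower shell is $n$ is followed for an exponential time of mean
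\[
h_n=hK_n^{-\alpha},\qquad h>0,\quad 0\le\alpha<\tfrac23 .
\]
The case $\alpha=0$ is the constant step of \cite{AMM}. The excluded endpoint $\alpha=2/3$ is the turnover time in Kolmogorov's theory.

\subsection{Main results}

Let $E_{\ge j}$ be the energy in the shells from $j$ on, and let $\Pi_j$ be the energy flux past the $j$th shell. Take $\Lambda$ above an absolute constant and the Galerkin cutoff above a fixed power of $1/\nu$. Theorem~\ref{thm:zeroth} shows that every stationary measure satisfies
\[
\EE\|u\|_{L^2}^2\le C,\qquad \EE E_{\ge j}\le CK_j^{-1+\alpha/2},\qquad \EE\,\Pi_j=\eps-O\big(\nu K_j^{1+\alpha/2}\big),
\]
uniformly in $\nu$ and in the cutoff, the last estimate holding beyond the forced shells. This is the zeroth law, with a spectrum bounded by $k^{-2+\alpha/2}$ and a constant flux up to wavenumber $\nu^{-2/(2+\alpha)}$. As $\alpha\uparrow2/3$ these exponents tend to Kolmogorov's $k^{-5/3}$ and $\nu^{-3/4}$. Theorem~\ref{thm:spectrum} gives a matching lower bound on the spectrum, up to a logarithm, when $\alpha<1/6$. Corollary~\ref{cor:inviscid} passes to $\nu=0$.

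The exponent is the one suggested by the random coupling models of Kraichnan \cite{Kr} and of Frisch, Lesieur and Brissaud \cite{FLB}. A memory time $h_n$ gives a flux $h_nK_n^2E_n^2$, where $E_n$ is the energy of shell $n$. In those models the true nonlinearity is replaced by random couplings and the statistics close. Here it remains as the mean drift, and it is not a perturbation. On a spatially concentrated field it moves energy at the rate $K_n^{5/2}E_n^{3/2}$, which at small scales far exceeds $h_nK_n^2E_n^2$. Most of our work goes into controlling this term.

\begin{remark}
Our constants depend on $h$, so nothing is claimed for \eqref{NS} itself. Nor do we treat the cyclic two-dimensional splitting of \cite{AMM}. We use a random order, a decomposition into rotations and randomly chosen bases, versions of which are all suggested in \cite[Sections~2 and~6]{AMM}, and we leave forcing and viscosity unsplit. The lower bound on the spectrum remains open for $\alpha\ge1/6$.
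\end{remark}

\subsection*{Organization of paper}
Section~\ref{sec:model} builds the splitting. Section~\ref{sec:transfer} states two lemmas on the transfer of energy between shells. From them we derive the zeroth law in Section~\ref{sec:zeroth}, the spectrum in Section~\ref{sec:spectrum} and the inviscid limit in Section~\ref{sec:limit}. The two lemmas are proved in the Appendix.

\section{Galerkin approximations of 3D Navier-Stokes}\label{sec:model}

\subsection{Constructing the splitting}

Give $\mathbb T^3=\mathbb R^3/(2\pi\mathbb Z)^3$ its normalized Lebesgue measure. Let $H$ be the space of real, mean zero, divergence free $L^2$ fields, with norm $|\cdot|$. For $k\in\mathbb Z^3\setminus\{0\}$ let
\[
H_k=\{a\cos(k\cdot x)+a'\sin(k\cdot x):\ a,a'\perp k\},
\]
a space of dimension four, and let $u^k$ be the projection of $u$ on $H_k$.

Fix an integer $\Lambda\ge4$ and put $K_n=\Lambda^n$. The shells are $S_1=\{1\le|k|_\infty\le K_1\}$ and $S_n=\{K_{n-1}<|k|_\infty\le K_n\}$ for $n\ge2$. Let $X_n$ be the span of the $H_k$ with $k\in S_n$; its dimension is $d_n\asymp K_n^3$. The state space is $X=X_1\oplus\dots\oplus X_N$. Shell indices run over $1,\dots,N$, and sums over $k$ take one element from each pair $\pm k$ with $|k|_\infty\le K_N$. We write $u_n$ for the projection of $u$ on $X_n$, and
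\[
E=|u|^2,\qquad E_n=|u_n|^2,\qquad E_{>j}=\sum_{n>j}E_n,
\]
with $E_{\ge j}$ and $E_{\le j}$ defined in the same way.

The Galerkin nonlinearity is given by $\la B(u),w\ra=b(u,u,w)$ for $w\in X$. The form $b$ is antisymmetric in its last two arguments. A unit vector $e\in H_k$ is a shear flow, so $b(e,e,\cdot)=0$. If $\{f_i\}$ is an orthonormal basis of $X\cap e^\perp$, the advection of $u$ by $u_ee$ is therefore $\sum_{i<i'}V_{e,f_i,f_{i'}}(u)$. Summing over $e$ in a basis of each $H_k$ splits $B$ into rotations. We use bases adapted to the shells and draw them afresh for every rotation.

Precisely, fix $k$ and shells $m,n$, and write $\ell=\min(m,n)$ throughout. Let $e$ be uniform on the unit sphere of $H_k$. Given $e$, let $(f,g)$ be a uniform orthonormal pair with $f\in X_m\cap e^\perp$ and $g\in X_n\cap e^\perp$. Let $\tau$ be an independent exponential variable of mean one. The symbol $\EE$ denotes the average over $(e,f,g,\tau)$. Following $V_{e,f,g}$ for time $h_\ell\tau$ takes $u$ to the state $u'$ with
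\begin{equation}\label{rot}
u'_f=u_f\cos\theta-u_g\sin\theta,\qquad u'_g=u_g\cos\theta+u_f\sin\theta,\qquad \theta=h_\ell\tau\,u_e\,b(e,f,g),
\end{equation}
all other coordinates being unchanged. With $d^k_n=\dim(X_n\cap e^\perp)$, the random splitting is the jump process with generator
\begin{equation}\label{J}
\JJ\varphi(u)=\frac12\sum_k\sum_{m,n}r_{kmn}\,\EE[\varphi(u')-\varphi(u)],\qquad r_{kmn}=\frac{4d^k_m(d^k_n-\mathbf 1_{m=n})}{h_\ell}.
\end{equation}
The numerator counts basis elements, so each building block is used on average once per time $h_\ell$. Exchanging $f$ and $g$ changes the sign of $\theta$ and gives the same map.

\subsection{Conservation and convergence}

The map \eqref{rot} is a rotation through an angle that depends only on a conserved coordinate. It therefore preserves $E$ and Lebesgue measure. Averaging the expansion of $b(e,v_m,w_n)$ over bases, and using $4\EE[u_ee]=u^k$, gives
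\begin{equation}\label{mean}
r_{kmn}\,\EE[\theta\,v_fw_g]=b(u^k,v_m,w_n),\qquad v,w\in X .
\end{equation}
So the part of $\JJ\varphi$ that is linear in $\theta$ equals $\la B(u),\nabla\varphi\ra$. For fixed $N$ and $\varphi\in\mathcal C^2$, the rest is $O(h)$ locally uniformly as $h\to0$.

\subsection{Adding forcing and dissipation}

Fix $\sigma_i\in X_1\oplus\dots\oplus X_{n_0}$ with $\eps>0$, and let $N\ge n_0$ and $0<\nu\le1$. Between jumps the state solves $du=\nu\Delta u\,dt+\sum_i\sigma_i\,dW_i$, whose generator we call $\LL_0$. The full process is Feller, with generator $\LL=\LL_0+\JJ$. Since $\JJ$ annihilates functions of $E$,
\begin{equation}\label{LE}
\LL\,\psi(E)=\psi'(E)\big(2\eps-2\nu|\nabla u|^2\big)+2\psi''(E)\sum_i\la\sigma_i,u\ra^2 .
\end{equation}
Powers of $E$ are thus Lyapunov functions. For each $\nu$ and $N$ stationary measures exist, and they have moments of all orders. Let $\mu$ be any one of them and $\Em$ its expectation. Applying \eqref{LE} to $E$ and to $(1+E)^{a+1}$ gives
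\begin{equation}\label{balance}
\nu\Em|\nabla u|^2=\eps,\qquad \nu\Em\big[(1+E)^a|\nabla u|^2\big]\le C_a\Em(1+E)^a\quad(a=0,1,\dots).
\end{equation}
The flux past shell $j$ is $\Pi_j=-\frac12\JJ E_{\le j}=\frac12\JJ E_{>j}$.

Constants $c_0,C_0$ are absolute and may change from line to line. Other constants, including those implied by $\lesssim$, may depend on $\Lambda,h,\alpha$, the forcing and the order of a moment. They never depend on $\nu,N,\mu,u$ or a shell index. We fix
\[
\eta=\frac{1-6\alpha}{20}\ \text{ if }\alpha<\frac16,\qquad \eta=\frac{2-3\alpha}{30}\ \text{ otherwise},
\]
so that $0<\eta\le1/20$ and $6\eta\le1-3\alpha/2$.

\section{Energy transfer between shells}\label{sec:transfer}

By \eqref{rot}, one rotation changes $u_g^2$ by
\begin{equation}\label{change}
(u_f^2-u_g^2)\sin^2\theta+u_fu_g\sin2\theta .
\end{equation}
The first term exchanges energy as a collision does in Kac's model \cite{Kac}. The second contains the Euler nonlinearity. The exchange from shell $m$ to shell $n$, and its forward and backward totals across shell $j$, are
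\[
T_{mn}=\sum_kr_{kmn}\EE[u_f^2\sin^2\theta],\qquad F_j=\sum_{m\le j<n}T_{mn},\qquad G_j=\sum_{m\le j<n}T_{nm}.
\]
Let $s_{kn}=\min(1,|k|_\infty/K_n)$. This is roughly the fraction of $S_n$ that a shift by $k$ moves outward. Define
\[
\rho_n=\sum_k\min\Big\{\frac{K_n^3}{h_n},\,h_nK_n^2s_{kn}|u^k|^2\Big\},\qquad \pi_n=\rho_nE_n,
\]
and let $\gamma_n$ be the same sum as $\rho_n$ with $s_{kn}$ replaced by $1$. We have $s_{kn}\ge1/K_n$ always, and $s_{kn}\ge1/\Lambda$ for $k\in S_n$. Hence
\begin{gather}
\rho_n\ge\min\{K_n^3/h_n,\ h_nK_nE\},\qquad \gamma_n\ge\min\{K_n^3/h_n,\ h_nK_n^2E\},\label{rates}\\
E_n\lesssim K_n^{-1+\alpha/2}\pi_n^{1/2}+K_n^{-3}\pi_n .\label{En}
\end{gather}
Our aim is therefore to bound $\Em\pi_n$. The first lemma relates $\pi_n$ to the flux.

\begin{lemma}\label{lem:transfer}
If $\Lambda$ exceeds an absolute constant, then for all $u\in X$ and $j<N$,
\begin{gather}
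F_j\ge c_0\pi_j,\qquad G_j\le C_0\sum_{n>j}(K_j/K_n)^3\pi_n,\label{FG}\\
|\JJ E_{>j}-F_j+G_j|\le C_0(F_jG_j)^{1/2}+C_0\big(K_j^3F_jE_{>j}/h_j\big)^{1/2},\label{crude}\\
F_j\le C_0hK_j^{1-\alpha/2}E_{\ge j}\sum_n\min(K_n,K_j)^{1-\alpha/2}E_n.\label{Fup}
\end{gather}
\end{lemma}

The last term in \eqref{crude} is harmless only when $E$ is very large. To do better we divide each shell into a part that is spread out and a remainder.

\subsection{A norm that detects concentration}

Let $i_n$ be the least integer with $2^{i_n}\ge K_n$. For $0\le i\le i_n$ let $P_{n,i}$ project on the wavevectors of $S_n$ within distance $2^i$, in the maximum norm, of the complement of $S_n$. There are $O(2^iK_n^2)$ of them, and $P_{n,i_n}$ is the identity on $X_n$. Let $\mathcal D_n$ consist of the following $O(K_n^4)$ unit vectors of $X_n$:
\begin{itemize}
\item an orthonormal basis of each $H_k\subset X_n$;
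\item the normalized vectors representing the nonzero functionals $z\mapsto(P_{n,i}z)^{(a)}(x)$, where $0\le i\le i_n$, $a=1,2,3$ labels a component, and $x$ lies on the grid of mesh $2\pi/(100K_n)$.
\end{itemize}
Fix an even integer $q\ge20/\eta$ and set
\[
\|z\|_n=K_n^{3/2}\Big(\sum_{w\in\mathcal D_n}\la z,w\ra^q\Big)^{1/q},\qquad z\in X_n.
\]
Before normalization, the vectors of the second kind have squared length $O(2^iK_n^2)$. By Bernstein's inequality the grid controls the supremum. So for every plane wave $e$ of norm one,
\begin{equation}\label{flat}
|z_e|\lesssim K_n^{-3/2}\|z\|_n,\qquad \|P_{n,i}z\|_{L^\infty}\lesssim(2^i/K_n)^{1/2}\|z\|_n .
\end{equation}
A uniform unit vector $g\in X_n\cap e^\perp$ is spread out. All moments of $K_n^{3/2}\la g,w\ra$ are bounded, so Minkowski's inequality gives
\begin{equation}\label{gflat}
\big(\EE\|g\|_n^a\big)^{1/a}\lesssim K_n^{4/q}\le K_n^{\eta/5}\qquad\text{for every }a\ge1.
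\end{equation}

\subsection{The energy balance of one shell}

Call $U:X_n\to[0,\infty)$ a \emph{penalty} if it is $\mathcal C^1$, $U(0)=0$ and $\la\nabla U(z),z\ra\ge2U(z)$. Define
\[
Q(u_n)=\min_{z\in X_n}\big\{|u_n-z|^2+U(z)\big\},\qquad \Phi_n=E_n-Q(u_n).
\]
Let $z$ be a minimizer and $v=u_n-z$. Then $2v=\nabla U(z)$. Hence $\la v,z\ra\ge U(z)$ and $|z|^2+|v|^2\le E_n$. Also $U(z)\le Q\le E_n$. An increment $\omega\in X_n$ can be added either to $v$ or to $z$, which gives
\begin{equation}\label{rem}
\mathcal R(\omega):=Q(u_n+\omega)-Q(u_n)-2\la v,\omega\ra\le\min\big\{|\omega|^2,\ U(z+\omega)-U(z)-\la\nabla U(z),\omega\ra\big\}.
\end{equation}
In particular $Q$ is locally Lipschitz, with constant at most $2|u_n|$ at $u_n$. Put
\[
I_n=\frac12\sum_k\sum_{m,m'}r_{kmm'}\,\EE\,\mathcal R(u'_n-u_n).
\]

Say that $k$ \emph{links} $m$ and $n$ if $p\in S_m$ and $p+k\in S_n$ for some $p$. If $m\le n-2$, such a $k$ lies in $S_{n-1}\cup S_n\cup S_{n+1}$. Say that $k$ is \emph{small} for the pair $m,n$ if it links them and $h_\ell^2|u^k|^2\le K_\ell$. Set
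\[
\Theta_{mn}=K_\ell^2E_m\sum_{k\text{ small for }m,n}s_{kn}|u^k|^2 .
\]

\begin{lemma}\label{lem:shell}
Let $\Lambda$ be as in Lemma~\ref{lem:transfer}. For every $n$, every penalty $U$ and every $u\in X$,
\begin{multline}\label{shell}
\JJ\Phi_n\ge\sum_m(T_{mn}-T_{nm})+c\gamma_nU(z)-I_n\\
-C\Big[\big(h_n^{-1}+\gamma_nK_n^{-3}\big)\|z\|_n^2+\sqrt n\,\|z\|_n\sum_{m\ne n}\Theta_{mn}^{1/2}+h_nK_n^{2/3}E\,E_{\ge n-1}\Big],
\end{multline}
with $c,C>0$ independent of $U$. Moreover,
\begin{gather}
\Theta_{mn}\le\min(1,K_n/K_m)^{1/3}\,\pi_m/h_n\qquad(m\ne n),\label{Theta}\\
\sum_k\sum_mr_{kmn}\big(\EE\,\theta^4(|u_f|+|u_g|)^4\big)^{1/2}\lesssim h_nK_n^2E\,E_{\ge n-1}.\label{jumps}
\end{gather}
\end{lemma}

Here is the idea. The Euler drift acts on $\Phi_n$ through $b(u,u,z)$, and $z$ is bounded in $L^\infty$. Within the shell $b(u,z,z)=0$, while $b(u,v,z)$ is absorbed because the random rotations damp $v$ at rate $\gamma_n$. The energy they remove comes back in random directions. Those directions are spread out, so the returning energy joins $z$ at little cost $I_n$.

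The decomposition is modelled on that of Da Prato and Debussche \cite{DPD}, with the stochastic convolution replaced by the minimizer in a Moreau envelope \cite{Mo}.

\section{Anomalous dissipation}\label{sec:zeroth}

\begin{theorem}\label{thm:zeroth}
There is an absolute constant $\Lambda_0$ with the following property. Let $\Lambda\ge\Lambda_0$, $h>0$ and $0\le\alpha<2/3$, and fix the forcing. If $0<\nu\le1$, $N\ge n_0$ and $K_N\ge\nu^{-1-2/\eta}$, then every stationary measure $\mu$ satisfies
\begin{enumerate}
\item[(i)] $\nu\Em|\nabla u|^2=\eps$, and $\Em E^a\le C_a$ for every $a\ge1$;
\item[(ii)] $\Em E_{\ge j}\le CK_j^{-1+\alpha/2}$ for every $j$;
\item[(iii)] $\eps-C\nu K_j^{1+\alpha/2}\le\Em\Pi_j\le\eps$ for every $j\ge n_0$.
\end{enumerate}
The constants do not depend on $\nu$, $N$, $\mu$ or $j$.
\end{theorem}

Fix an integer $a\ge0$ and write $Z=(1+E)^a$. The theorem follows from the existence of a modified tail energy that grows under the splitting.

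\begin{lemma}\label{lem:tail}
For every sufficiently large $j_0$ and every $j<N$ there is a function $\Psi_j$ on $X$ with $\Em[Z\JJ\Psi_j]\lesssim\Em Z$ and
\begin{equation}\label{tail}
\JJ\Psi_j\ge c_0\pi_j-C_0\sum_{n>j}\Big(\frac{K_j}{K_n}\Big)^{1/3}\pi_n-CK_{j_0}^{-\eta/2}\sum_mK_m^{-3\eta/2}\pi_m-C_{j_0}.
\end{equation}
Only the last constant depends on $j_0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:zeroth}]
Let $\lambda_n=1+(\nu K_n)^\eta$ and $M=\max_{n\le N}\Em[Z\pi_n]/\lambda_n$, which is finite. We show that $M\lesssim\Em Z$.

In the last shell, $\pi_N\lesssim E|\nabla u|^2$ and $\lambda_N\ge\nu^{-2}$. Using \eqref{balance} twice, together with $E\le|\nabla u|^2$,
\[
\Em[Z\pi_N]\lesssim\nu^{-1}\Em[Z(1+E)]\lesssim\nu^{-2}\Em Z\le\lambda_N\Em Z .
\]
For $j<N$, multiply \eqref{tail} by $Z$ and take expectations. We have $\lambda_n\le(K_n/K_j)^\eta\lambda_j$ for $n\ge j$, and $\lambda_m\le2K_m^\eta$. Therefore
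\[
c_0\Em[Z\pi_j]\le C_{j_0}\Em Z+\big(C_0\Lambda^{-1/4}+CK_{j_0}^{-\eta/2}\big)M\lambda_j .
\]
Choose $\Lambda_0$, and then $j_0$, so that the bracket is at most $c_0/2$. This gives
\begin{equation}\label{pibound}
\Em[Z\pi_n]\lesssim\lambda_n\Em Z\qquad\text{for all }n\le N.
\end{equation}

If $\nu K_n\le1$, then \eqref{En}, \eqref{pibound} and the Cauchy-Schwarz inequality give $\Em[ZE_n]\lesssim K_n^{-1+\alpha/2}\Em Z$. If $\nu K_n>1$, the same bound follows from \eqref{balance}, because $E_n\lesssim K_n^{-2}|\nabla u|^2$. Taking $a=0$ and summing over $n\ge j$ proves (ii). Summing over all $n$ gives $\Em(1+E)^{a+1}\lesssim\Em(1+E)^a$, and (i) follows by induction.

Finally, $\Em\LL E_{\le j}=0$ reads $\Em\Pi_j=\eps-\nu\sum_{n\le j}\Em|\nabla u_n|^2$ for $j\ge n_0$. With (ii) this proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
\emph{Extreme energies.} By \eqref{FG}, \eqref{crude} and Young's inequality,
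\[
\JJ E_{>j}\ge c_0\pi_j-C_0\sum_{n>j}(K_j/K_n)^3\pi_n-C_0K_j^3E_{>j}/h_j .
\]
If $E\ge K_j^2/(2h_j^2)$, then \eqref{rates} gives $\rho_n\ge\frac12(K_n/K_j)^{1/3}K_j^3/h_j$ for $n>j$. The last term is then covered by the first sum in \eqref{tail}. If $E\le2h_j/K_j^3$, the last term is bounded by $2C_0$. In both ranges $E_{>j}$ satisfies \eqref{tail}. If $j<j_0$, the last term is bounded by some $C_{j_0}$ in the remaining range, and we take $\Psi_j=E_{>j}$.

\smallskip\noindent\emph{Intermediate energies.} Let $j\ge j_0\ge n_0$. Let $R$ be a power of two in $[h_j/K_j^3,\,K_j^2/h_j^2]$ and suppose $R/2\le E\le2R$. For $n>j$ let $\Phi_n^R$ correspond to the penalty
\[
U(z)=\kappa_n\|z\|_n^2,\qquad \kappa_n=K_n^{-2}\Big(1+\frac{K_n^{3\eta}}{h_n^2R}\Big).
\]
By \eqref{Theta} and Young's inequality,
\[
\sqrt n\,\|z\|_n\sum_{m\ne n}\Theta_{mn}^{1/2}\lesssim\sum_mK_{\max(m,n)}^{-2\eta}\pi_m+n^2K_n^{2\eta}\|z\|_n^2/h_n .
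\]
By \eqref{rates} we have $\gamma_n\kappa_n\ge K_n^{3\eta}/(2h_n)$, and clearly $\gamma_n\kappa_n\ge\gamma_nK_n^{-2}$. So for large $j_0$ the term $c\gamma_nU(z)$ in \eqref{shell} absorbs every multiple of $\|z\|_n^2$.

H\"older's inequality bounds the second derivative of $\|\cdot\|_n^2$ in a direction $\omega$ by $2(q-1)\|\omega\|_n^2$. Thus $\mathcal R(\omega)\le q\kappa_n\|\omega\|_n^2$ by \eqref{rem}. The jump of $u_n$ is a multiple of $g$, or a combination of $f$ and $g$ when both lie in $X_n$. Its coefficients are at most $|\theta|(|u_f|+|u_g|)$. By \eqref{gflat} and \eqref{jumps},
\[
I_n\lesssim\kappa_nK_n^{\eta}\,h_nK_n^2E\,E_{\ge n-1}\lesssim\big(h_nK_n^\eta E+K_n^{\alpha+4\eta}\big)E_{\ge n-1}.
\]
Now sum \eqref{shell} over $n>j$. Since $\alpha<2/3$, the resulting sums are geometric, and
\[
\sum_{n>j}\JJ\Phi^R_n\ge F_j-G_j-C\sum_{n>j}\sum_mK_{\max(m,n)}^{-2\eta}\pi_m-C\sum_{m\ge j}\big(h_mK_m^{2/3}E+K_m^{\alpha+4\eta}\big)E_m .
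\]
For $m\ge j$ we have $h_m^2E\le2K_m^2$, so \eqref{rates} gives $h_mK_m^{2/3}EE_m\le2K_m^{-1/3}\pi_m$. By \eqref{En} and the choice of $\eta$, $K_m^{\alpha+4\eta}E_m\lesssim K_m^{-2\eta}(1+\pi_m)$. The two error sums are therefore $O\big(1+K_j^{-\eta/2}\sum_mK_m^{-3\eta/2}\pi_m\big)$. In view of \eqref{FG}, the function $\sum_{n>j}\Phi_n^R$ satisfies \eqref{tail} in this range.

\smallskip\noindent\emph{Gluing.} Take a smooth $\chi\ge0$, supported in $[\frac12,2]$, with $\sum_{R\in2^{\mathbb Z}}\chi(E/R)=1$ for $E>0$. Summing only over the values of $R$ above, set
\[
\Psi_j=E_{>j}-\sum_R\chi(E/R)\sum_{n>j}\big(E_n-\Phi_n^R\big).
\]
Because the jumps conserve $E$, the value of $\JJ\Psi_j$ at each point is a convex combination of $\JJ E_{>j}$ and the sums $\sum_{n>j}\JJ\Phi_n^R$. Each of these has positive weight only where it satisfies \eqref{tail}.

It remains to bound $\Em[Z\JJ\Psi_j]=-\Em\LL_0(Z\Psi_j)$. For $j\ge j_0$, the function $Z\Psi_j$ is locally a sum of at most four products $\psi(E)\Gamma$ with the following properties. The factor $\psi$ is smooth, with $|\psi|+E|\psi'|+E^2|\psi''|\lesssim Z$. The factor $\Gamma$ satisfies $0\le\Gamma\le E$, depends only on unforced shells, and has Lipschitz constant $O(|u_n|)$ in $u_n$. Unforced shells move smoothly between jumps, so It\^o's formula applies. By \eqref{LE},
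\[
|\LL_0(Z\Psi_j)|\lesssim Z\Big(1+\nu|\nabla u|^2+\nu\sum_nK_n^2E_n\Big)\lesssim Z\big(1+\nu|\nabla u|^2\big).
\]
The same bound is immediate for $\Psi_j=E_{>j}$. Now apply \eqref{balance}.
\end{proof}

\section{The energy spectrum}\label{sec:spectrum}

\begin{theorem}\label{thm:spectrum}
In the setting of Theorem~\ref{thm:zeroth}, suppose $\alpha<1/6$. There are $c,C>0$ and $j_1$, independent of $\nu$, $N$ and $\mu$, such that whenever $j\ge j_1$ and $\nu K_j^{1+\alpha/2}\le c$,
\[
\frac{c}{\log K_j}\,K_j^{-1+\alpha/2}\le\big(\Em E_{\ge j}^2\big)^{1/2}\le CK_j^{-1+\alpha/2}.
\]
\end{theorem}

Constant flux alone does not give the lower bound, since concentrated fields could carry the flux with much less energy. We show that a fixed fraction of it is carried by $F_j$. This requires a balance for one shell whose errors involve only that shell, its lower neighbor and higher shells. Put $P_m=\Em\pi_m$ and $\zeta=2-3\alpha-12\eta$.

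\begin{lemma}\label{lem:local}
Under the hypotheses of Theorem~\ref{thm:spectrum}, for all sufficiently large $n$,
\[
\Em\sum_m(T_{mn}-T_{nm})\lesssim\nu K_n^{1+\alpha/2}+K_n^{-2\eta}\sum_{m\ge n-1}(K_n/K_m)^{1/6}P_m+K_n^{-\zeta}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
We may assume $\nu K_j\le1$, so that $j<N$. By \eqref{En} we have $E_n^2\lesssim K_n^{\alpha-2}(1+E)\pi_n$. Thus \eqref{pibound} with $a=1$ gives
\begin{equation}\label{L2}
(\Em E_n^2)^{1/2}\lesssim\lambda_n^{1/2}K_n^{-1+\alpha/2}.
\end{equation}
Summing over $n\ge j$ proves the upper bound. By \eqref{Fup} and \eqref{L2},
\[
\Em F_j\lesssim jK_j^{1-\alpha/2}\big(\Em E_{\ge j}^2\big)^{1/2}.
\]
So it suffices to bound $\Xi=\Em F_j+\nu K_j^{1+\alpha/2}$ below by a positive constant, and then to choose $c$ small. We may assume $\Xi\le1$.

Let $i\le j$ be large. The sum of $\sum_m(T_{mn}-T_{nm})$ over $i<n\le j$ equals $(F_i-G_i)-(F_j-G_j)$. Lemma~\ref{lem:local} and \eqref{FG} therefore give
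\begin{equation}\label{back}
c_0P_i\le\Em F_i\le C_0\sum_{n>i}(K_i/K_n)^3P_n+C\Big(\Xi+K_i^{-\zeta}+\sum_{m\ge i}K_m^{-2\eta}P_m\Big).
\end{equation}
Fix a large $i_0\le j$, and for $m\ge i_0$ set
\[
\bar P_m=\Xi+K_{i_0}^{-\zeta}+(K_m/K_j)^\eta,\qquad M=\max_{m\ge i_0}P_m/\bar P_m .
\]
For $m>j$ we have $P_m\lesssim\lambda_m\lesssim\bar P_m$. For $i_0\le i\le j$, insert $P_m\le M(K_m/K_i)^\eta\bar P_i$ into \eqref{back} to get
\[
c_0P_i\le C\bar P_i+\big(C_0\Lambda^{-2}+CK_{i_0}^{-2\eta}\big)M\bar P_i .
\]
Hence $M\lesssim1$, provided $\Lambda_0$ and $i_0$ are large, with a constant independent of $i_0$.

Write $\bar P=\bar P_{i_0}$. By \eqref{back}, \eqref{FG} and \eqref{En},
\[
\Em(F_{i_0}+G_{i_0})\lesssim\bar P,\qquad \Em E_{>i_0}\lesssim K_{i_0}^{-1+\alpha/2}\bar P^{1/2}.
\]
If $c$ is small, Theorem~\ref{thm:zeroth}(iii) gives $\Em\Pi_{i_0}\ge\eps/2$. Then \eqref{crude} yields
\[
\eps\lesssim\bar P+K_{i_0}^{1+3\alpha/4}\bar P^{3/4}\lesssim K_{i_0}^{-1/2+3\alpha+9\eta}+K_{i_0}^{1+3\alpha/4}\big(\Xi+(K_{i_0}/K_j)^\eta\big)^{3/4}.
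\]
The first exponent on the right is negative, by the choice of $\eta$. Fix $i_0$ so large that this term contributes at most $\eps/2$. Then $\Xi+(K_{i_0}/K_j)^\eta$ is bounded below, and so is $\Xi$ once $j$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $K=K_n$ and $\delta=K^{-3/2+3\eta}$. We use a penalty that does not involve the total energy:
\[
U(z)=K^{-\eta q}\,\|z\|_n^q\,\big(|z|^2+\delta^2\big)^{1-q/2}.
\]
Since $U(z)\le E_n$ and $|z|^2\le E_n$, any minimizer satisfies
\begin{equation}\label{zsmall}
\|z\|_n^2\le K^{2\eta}(E_n+\delta^2).
\end{equation}
The function $\Phi_n$ depends only on the unforced shell $u_n$ and has Lipschitz constant $O(|u_n|)$. Stationarity and Theorem~\ref{thm:zeroth}(ii) give
\[
\Em\JJ\Phi_n\lesssim\nu K^2\Em E_n\lesssim\nu K^{1+\alpha/2}.
\]
It remains to bound $I_n$ and the bracket in \eqref{shell}.

\smallskip\noindent\emph{Large energies.} The definition of $\Theta_{mn}$ gives $\sum_{m\ne n}\Theta_{mn}^{1/2}\lesssim KE$. Also $\gamma_n\lesssim K^2E$, and $I_n\lesssim K^2E^2$ by \eqref{rem} and \eqref{jumps}. With \eqref{zsmall}, all errors are at most $CK^3(1+E)^2$. By Theorem~\ref{thm:zeroth}(i), the event $\{E>K^\eta\}$ contributes $O(K^{-2})$. From now on assume $E\le K^\eta$.

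\smallskip\noindent\emph{The term $I_n$.} Let $y\in X_n$, let $w\in X_n$ be a unit vector, and put $D^2=|y|^2+\delta^2$ and $t=\|y\|_n/D$. If $y_w^2\le D^2/(2q)$, the second derivative of $D^{2-q}$ along $w$ is at most $-\frac12(q-2)D^{-q}$. The product rule and H\"older's inequality then give
\begin{equation}\label{hess}
K^{\eta q}\,\partial_w^2U(y)\le q^2t^{q-2}\|w\|_n^2+2q^2t^{q-1}\|w\|_n-\tfrac12(q-2)t^q\le C_q\|w\|_n^q .
\end{equation}

Consider a rotation with $f\in X_m$ and $g\in X_n$. Call it \emph{typical} if
\begin{gather*}
\tau\le K^{\eta/2},\qquad |b(e,f,g)|\le K^{\eta/2-3/2}K_\ell,\qquad |u_f|+|u_g|\le K^{\eta/2}K_\ell^{-3/2}\sqrt E,\\
\|g\|_n\le K^{\eta/2},\qquad |z_g|\le|z|/K,
\end{gather*}
and if the last two bounds also hold for $f$ when $m=n$. By \eqref{gflat}, Lemmas~\ref{lem:lattice} and~\ref{lem:pairs}, and Markov's inequality, a rotation fails to be typical with probability $O(K^{-20})$, uniformly in $k$ and $m$.

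For a typical rotation the jump $\omega=u_n'-u_n$ satisfies $|\omega|\lesssim K^{5\eta/2-3/2}=K^{-\eta/2}\delta$. If $\omega\ne0$, its direction $w$ has $\|w\|_n\le2K^{\eta/2}$ and $|z_w|\le2|z|/K$. For large $n$, \eqref{hess} therefore applies along the segment from $z$ to $z+\omega$. Hence
\[
\mathcal R(\omega)\lesssim K^{-\eta q/2}|\omega|^2\le K^{-10}|\omega|^2 .
\]
For the other rotations we use $\mathcal R(\omega)\le|\omega|^2$ and the Cauchy-Schwarz inequality. By \eqref{jumps}, $I_n\lesssim K^{-8}E^2\lesssim K^{-2}$.

\smallskip\noindent\emph{The bracket.} Let $\Sigma=\sum_{m\ge n-1}(K/K_m)^{1/6}\pi_m$. Since $E\le K^\eta$ and $n$ is large, we have $\rho_i=h_iK_i^2\sum_ks_{ki}|u^k|^2$ for all $i\ge n-1$. Two consequences are
\[
h_nK^{2/3}EE_{\ge n-1}\lesssim K^{-1/3}\Sigma,\qquad \sum_{m\le n-2}K_m^2E_m\lesssim\rho_i/h_i\quad(i\ge n-1).
\]
For $m\le n-2$ we have $\Theta_{mn}\le K_m^2E_m(E_{n-1}+E_n+E_{n+1})$. So $\sum_{m\le n-2}\Theta_{mn}\lesssim\Sigma/h_n$. Using \eqref{Theta} for $m\ge n-1$, we obtain $\sum_{m\ne n}\Theta_{mn}^{1/2}\lesssim(n\Sigma/h_n)^{1/2}$. By Young's inequality, \eqref{zsmall} and \eqref{En}, the bracket is at most a constant times
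\[
K^{-2\eta}\Sigma+n^2K^{\alpha+2\eta}\|z\|_n^2\lesssim K^{-2\eta}\Sigma+K^{\alpha+5\eta}(E_n+\delta^2)\lesssim K^{-2\eta}\Sigma+K^{-\zeta}.
\]
Taking expectations in \eqref{shell} completes the proof.
\end{proof}

\section{Convergence as viscosity goes to zero}\label{sec:limit}

Call $\varphi$ a \emph{test function} if it depends on finitely many shells and is $\mathcal C^2$ with bounded second derivatives. Let $\JJ^\infty$ be the operator \eqref{J} with $N=\infty$.

\begin{corollary}\label{cor:inviscid}
Every sequence of stationary measures as in Theorem~\ref{thm:zeroth}, with $\nu\to0$, has a subsequence converging weakly on $H$. Any limit $\mu_0$ has finite moments of all orders and is stationary for the forced model without viscosity, in the sense that
\[
\int\Big(\JJ^\infty\varphi+\frac12\sum_iD^2\varphi(\sigma_i,\sigma_i)\Big)\,d\mu_0=0
\]
for every test function. Under $\mu_0$ the mean flux past every shell $j\ge n_0$ is exactly $\eps$. If $\alpha<1/6$, then $\int\|u\|_{H^s}^4\,d\mu_0$ is finite for $s<\frac12-\frac\alpha4$ and infinite for $s>\frac12-\frac\alpha4$.
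\end{corollary}

\begin{proof}
Tightness in $H$ and the moment bounds follow from Theorem~\ref{thm:zeroth}(i) and (ii).

Let $\varphi$ depend on the first $j$ shells. Only terms with $\ell\le j$ appear in $\JJ^\infty\varphi$. By \eqref{mean}, their parts linear in $\theta$ sum to $b(u,u,\nabla\varphi)$. The remainder of each term is $O(r_{kmn}(1+E)\EE\theta^2)$. By Lemma~\ref{lem:lattice}, these remainders add up to at most $C_\varphi(1+E)|u^k|^2$ for each $k$. So $\JJ^\infty\varphi$ is continuous on $H$ and bounded by $C_\varphi(1+E)^2$.

For $u\in X$ and $N>j$, the difference $\JJ^\infty\varphi-\JJ\varphi$ consists of remainders with $k\in S_N$. It is at most $C_\varphi(1+E)E_N$, whose mean tends to zero. We may thus pass to the limit in $\Em\LL\varphi=0$. The choice $\varphi=E_{\le j}$ gives the flux. The bounds of Theorem~\ref{thm:spectrum} pass to $\mu_0$ for every $j\ge j_1$, and they imply the last assertion.
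\end{proof}

\appendix

\section{Transfer lemmas}

In this appendix all implied constants are absolute, apart from their dependence on the order of a moment.

\subsection{Lattice sums}

For a unit vector $e\in H_k$ define $A_e^{mn}:X_m\cap e^\perp\to X_n\cap e^\perp$ by $\la A_e^{mn}f,g\ra=b(e,f,g)$. Let $\beta_{kmn}=\max_e\|A_e^{mn}\|_{\HS}^2$. This is symmetric in $m,n$ and vanishes unless $k$ links them.

\begin{lemma}\label{lem:lattice}
If $\Lambda$ exceeds an absolute constant, then $\|A_e^{mn}\|\lesssim K_\ell$ and
\[
\sum_{n\ge m}\beta_{kmn}\asymp K_m^5,\qquad \sum_{n>m}\beta_{kmn}\lesssim K_m^5s_{km}.
\]
The last inequality can be reversed when $m<N$.
\end{lemma}

\begin{proof}
The operator bound follows from $\|e\|_{L^\infty}\le\sqrt2$ and antisymmetry. Write $e=\hat e\,\exp(ik\cdot x)+\text{c.c.}$, with $|\hat e|^2=1/2$. Restricting to $e^\perp$ does not change the Hilbert-Schmidt norm, because $b(e,e,\cdot)=0$. The projection from $p^\perp$ to $(p+k)^\perp$ has singular values $1$ and $|\cos\angle(p,p+k)|$. Hence
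\begin{equation}\label{HS}
\|A_e^{mn}\|_{\HS}^2\asymp\sum_{p\in S_m,\ p+k\in S_n}|\hat e\cdot p|^2 .
\end{equation}
Only $O(K_m^3s_{km})$ points of $S_m$ are moved to higher shells by $k$. This gives both upper bounds.

For the lower bounds, note that $|\hat e\cdot p|^2$ has average $\gtrsim K_m^2$ over any box with all sides $\gtrsim K_m$, by the variance of $p$. By symmetry assume $k_1=|k|_\infty$. First let $m<N$.
\begin{itemize}
\item If $k_1\le2K_m$, consider the slab $K_m-\min(k_1,K_m/2)<p_1\le K_m$, $|p_2|,|p_3|\le K_m$. It lies in $S_m$, has $\gtrsim K_m^3s_{km}$ points, and is moved into $S_{m+1}$. The cross terms in $|\hat e\cdot p|^2$ cancel over the slab, so the average is again $\gtrsim K_m^2$.
\item If $k_1>2K_m$, use the box in which each $|p_a|$ lies in $[K_m/2,K_m]$ and $p_a$ has a fixed sign with $p_ak_a\le0$. There $K_m<|p+k|_\infty\le K_N$.
\end{itemize}
This reverses the last inequality, and it also gives the first lower bound when $k_1>K_m$.

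If $k_1\le K_m$, the set where $|p|_\infty,|p+k|_\infty\le K_m$ is a box with sides at least $K_m$. All but $O(\Lambda^{-3}K_m^3)$ of its points have $p,p+k\in S_m$. So $\beta_{kmm}\gtrsim K_m^5$ for large $\Lambda$.
\end{proof}

\subsection{Random pairs}

Let $A:\mathbb R^d\to\mathbb R^{d'}$ be linear, with $d,d'\ge3$. Either let $f,g$ be independent uniform unit vectors, or let $d=d'$, let $A$ be skew, and let $(f,g)$ be a uniform orthonormal pair. Put $\xi=\la Af,g\ra$, $\bar\xi=\|A\|_{\HS}/\sqrt{dd'}$ and $\theta=\lambda\tau\xi$ with $\lambda\in\mathbb R$.

\begin{lemma}\label{lem:pairs}
Let $y\in\mathbb R^d$ and $w,w'\in\mathbb R^{d'}$. For each $a\ge1$ the $L^a$ norms of $\xi$, $y_f$ and $w_g$ are $O(\bar\xi)$, $O(|y|/\sqrt d)$ and $O(|w|/\sqrt{d'})$. Moreover:
\begin{enumerate}
\item[(a)] $\EE[y_f^2\sin^2\theta]\asymp\min(1,\lambda^2\bar\xi^2)|y|^2/d$ and $\EE[1-\cos\theta]\asymp\min(1,\lambda^2\bar\xi^2)$.
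\item[(b)] If $|\psi(t)|\le|t|^i$ with $i=1$ or $2$, then $|\EE[\psi(\theta)y_fw_g]|\lesssim|\lambda|^i\,\bar\xi^{\,i-1}\|A\||y||w|/(dd')$.
\item[(c)] $\big|\EE[(1-\cos\theta)w_gw'_g]-\EE[1-\cos\theta]\la w,w'\ra/d'\big|\lesssim\lambda^2\|A\|\,\|A\|_{\HS}|w||w'|/(dd'^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $f$, the vector $g$ is uniform on the sphere of a space that contains $Af$ and has dimension $d'$ or $d'-1$. So $\xi$ is $|Af|$ times an independent coordinate of a uniform unit vector. In a singular basis, $|Af|^2/\|A\|_{\HS}^2$ is a convex combination of the squared coordinates of $f$. Jensen's inequality then gives the moment bounds. It also gives $\EE|\xi|^{-1/2}\lesssim\bar\xi^{-1/2}$ when $A\ne0$.

(a) Averaging over $\tau$ turns $\sin^2(t\tau)$ into $2t^2/(1+4t^2)$ and $1-\cos(t\tau)$ into $t^2/(1+t^2)$. The upper bounds follow from the moment bounds. The lower bounds hold because, with probability at least $1/2$, both $|\xi|\ge c_0\bar\xi$ and $|y_f|\ge c_0|y|/\sqrt d$.

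(b) By symmetry, $\EE[\psi(\theta)g\mid f]=c(f)Af$ for a scalar $c(f)$. Taking the inner product with $Af$ shows that $|c(f)|\lesssim|\lambda|^i(|Af|/\sqrt{d'})^{i-1}/d'$. Now apply H\"older's inequality to $\EE[c(f)\la f,A^Tw\ra y_f]$.

(c) The conditional mean $\EE[1-\cos\theta\mid g]$ is a function of $|A^Tg|^2$ with Lipschitz constant $O(\lambda^2/d)$. The variance of $|A^Tg|^2$ is at most $2\|A\|^2\|A\|_{\HS}^2/d'^2$. The left side of (c) is the covariance of this conditional mean with $w_gw_g'$, so the Cauchy-Schwarz inequality concludes.
\end{proof}

We apply this lemma conditionally on $e$, with $\lambda=h_\ell u_e$. Let $y^\perp=y-y_ee$ and
\[
t_{kmn}=\min\big\{1,\ h_\ell^2|u^k|^2\beta_{kmn}/(d_md_n)\big\}.
\]
For fixed $y$, each of $u_e^2$, $\|A_e^{mn}\|_{\HS}^2$ and $|y^\perp|^2$ is a nonnegative quadratic form in $e$ on the unit sphere of $H_k$. Such a form exceeds $c_0$ times its maximum with probability at least $0.9$. So, with probability at least $1/2$,
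\begin{equation}\label{goode}
u_e^2\gtrsim|u^k|^2,\qquad \|A_e^{mn}\|_{\HS}^2\gtrsim\beta_{kmn},\qquad |y^\perp|^2\gtrsim|y|^2 .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:transfer}}

\emph{The exchange terms.} Let $T^k_{mn}$ be the $k$th term of $T_{mn}$. By Lemma~\ref{lem:pairs}(a) and \eqref{goode} with $y=u_m$,
\begin{equation}\label{Tk}
T^k_{mn}\asymp\frac{d_n}{h_\ell}\,t_{kmn}E_m=E_m\min\Big\{\frac{d_n}{h_\ell},\ \frac{h_\ell|u^k|^2\beta_{kmn}}{d_m}\Big\}.
\end{equation}
Sum this over $n>m=j$ and over $k$. Since $\sum_n\min(a,b_n)\ge\min(a,\sum_nb_n)$, Lemma~\ref{lem:lattice} gives $F_j\gtrsim\pi_j$.

For $m<n$ we have $\beta_{kmn}\lesssim K_m^5s_{km}\le K_m^4K_ns_{kn}$ and $h_m=h_n(K_n/K_m)^\alpha$. So \eqref{Tk} gives $T_{nm}\lesssim(K_m/K_n)^3\pi_n$, and \eqref{FG} follows.

If $m<j<n$, then any $k$ linking $m$ and $n$ lies in a shell of index at least $j$. Therefore
\[
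F_j\lesssim\sum_{m<j}h_mK_m^2E_mE_{\ge j}+h_jK_jE_j\sum_n\min(K_n,K_j)E_n,
\]
which implies \eqref{Fup}.

\smallskip\noindent\emph{The Euler term.} By \eqref{change},
\[
\JJ E_{>j}-F_j+G_j=\sum_{m\le j<n}\sum_kr_{kmn}\EE[u_fu_g\sin2\theta].
\]
If $t_{kmn}=1$, use $|\sin2\theta|\le1$. If $t_{kmn}<1$, write $\sin2\theta=2\theta+O(\theta^2)$. Apart from the linear term, the $k$th summand is in both cases at most a constant times
\[
r_{kmn}t_{kmn}\big(E_mE_n/(d_md_n)\big)^{1/2}\asymp(T^k_{mn}T^k_{nm})^{1/2}.
\]
These terms add up to $O((F_jG_j)^{1/2})$.

By \eqref{mean}, the linear terms for the pair $m,n$ sum to $2b(y,u_m,u_n)$, where $y$ is the sum of the $u^k$ with $t_{kmn}<1$. In the Fourier basis, the matrices of $b(u^k,\cdot,\cdot)$ for different $k$ have disjoint supports. Bounding their sum in the Hilbert-Schmidt norm and using \eqref{Tk},
\[
b(y,u_m,u_n)^2\le E_mE_n\sum_{k:\,t_{kmn}<1}|u^k|^2\beta_{kmn}\lesssim\frac{d_m}{h_m}\,T_{mn}E_n .
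\]
The Cauchy-Schwarz inequality in $(m,n)$ gives \eqref{crude}. \qed

\section{Proof of Lemma~\ref{lem:shell}}

Constants may again depend on $\Lambda$, $h$ and $\alpha$. Fix $n$. In all expectations $g\in X_n$ and $f\in X_m$.

\smallskip\noindent\emph{Summing over partner shells.} Let $E^{mn}$ be the sum of $|u^k|^2$ over the $k$ linking $m$ and $n$. Put $\bar E_i=E_{i-1}+E_i+E_{i+1}$. If $|m-n|\ge2$ then $E^{mn}\le\bar E_{\max(m,n)}$. If $|m-n|\le1$ then $E_m+E_n\le2\bar E_{\max(m,n)}$. In both cases $E^{mn}(E_m+E_n)\le2E\bar E_{\max(m,n)}$. Hence, for any exponent $a>\alpha$,
\begin{equation}\label{partner}
\sum_mh_\ell K_\ell^a\,E^{mn}(E_m+E_n)\lesssim h_nK_n^aE\,E_{\ge n-1}.
\end{equation}
By Lemmas~\ref{lem:lattice} and~\ref{lem:pairs}, the $(k,m)$ term of \eqref{jumps} is at most
\[
Ch_\ell|u^k|^2\beta_{kmn}\Big(\frac{E_m}{d_m}+\frac{E_n}{d_n}\Big)\lesssim h_\ell K_\ell^2|u^k|^2(E_m+E_n),
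\]
and it vanishes unless $k$ links $m$ and $n$. So \eqref{jumps} follows from \eqref{partner} with $a=2$.

If $k$ is small for $m,n$, then $h_m^2|u^k|^2\le K_m$. The minimum in the definition of $\rho_m$ is then attained by its second argument. For $m<n$, the bounds $s_{kn}\le s_{km}$ and $h_n\le h_m$ give $\Theta_{mn}\le\pi_m/h_n$. For $m>n$ we have $K_n^2s_{kn}\le(K_n/K_m)K_m^2s_{km}$, so $\Theta_{mn}\le(K_n/K_m)^{1-\alpha}\pi_m/h_n$. This proves \eqref{Theta}.

\smallskip\noindent\emph{The exact balance.} By \eqref{rot}, \eqref{change}, the definition of $\mathcal R$ and the symmetry between $f$ and $g$,
\[
\JJ\Phi_n=\sum_m(T_{mn}-T_{nm})-I_n+\mathcal A_1+\mathcal A_2,
\]
where
\[
\mathcal A_1=2\sum_{k,m}r_{kmn}\EE[(1-\cos\theta)v_gu_g],\qquad \mathcal A_2=\sum_{k,m}r_{kmn}\EE\big[u_f(u_g\sin2\theta-2v_g\sin\theta)\big].
\]
Call a contribution to the $(k,m)$ term \emph{negligible} if it is $O\big(h_\ell K_\ell^{1/2}|u^k|^2(E_m+E_n)\big)$. Only linking $k$ contribute. By \eqref{partner} with $a=2/3$, the negligible contributions are covered by the last term in \eqref{shell}.

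\smallskip\noindent\emph{The damping term $\mathcal A_1$.} Lemma~\ref{lem:pairs}(c) lets us replace $v_gu_g$ by $\la v^\perp,u_n^\perp\ra/d_n^k$. The error is $O(h_\ell K_\ell^{7/2}|u^k|^2E_n/d_n)$, which is negligible. Since $\la v,z\ra\ge U(z)$,
\[
\la v^\perp,u_n^\perp\ra=|v^\perp|^2+\la v,z\ra-v_ez_e\ge|v^\perp|^2+U(z)-|v_ez_e| .
\]
The first two terms on the right are nonnegative. For them we keep only $m\ge n$ and the event \eqref{goode} with $y=v$. By Lemmas~\ref{lem:pairs}(a) and~\ref{lem:lattice}, they contribute at least
\[
c\sum_k\sum_{m\ge n}\frac{d_m}{h_n}\,t_{kmn}\big(|v|^2+U(z)\big)\ge c'\gamma_n\big(|v|^2+U(z)\big).
\]
The term $v_ez_e$ vanishes unless $k\in S_n$. In that case only $m\le n+1$ occurs, and
\[
\sum_{m\le n+1}\frac{d_m}{h_\ell}\,t_{kmn}\lesssim\min\big\{K_n^3/h_n,\ h_nK_n^2|u^k|^2\big\}.
\]
By \eqref{flat}, its total contribution is $O(\gamma_nK_n^{-3/2}|v|\,\|z\|_n)$. So, up to negligible terms and for some $c_1>0$,
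\begin{equation}\label{A1}
\mathcal A_1\ge c_1\gamma_n\big(|v|^2+U(z)\big)-C\gamma_nK_n^{-3}\|z\|_n^2 .
\end{equation}

\smallskip\noindent\emph{The transport term $\mathcal A_2$.} Suppose $k$ links $m$ and $n$ but is not small. Lemma~\ref{lem:pairs}(b) with $i=1$ bounds its term by $CK_\ell|u^k||u_m||u_n|$. This is negligible, since $h_\ell|u^k|>K_\ell^{1/2}$.

If $k$ is small, replace $\sin\theta$ by $\theta$ and $\sin2\theta$ by $2\theta$. The error is negligible by Lemma~\ref{lem:pairs}(b) with $i=2$, because $\|A_e^{mn}\|\lesssim K_\ell$ and $\bar\xi\lesssim K_\ell^{-1/2}$. By \eqref{mean} and $u_n-v=z$, what remains of $\mathcal A_2$ is
\[
2\sum_mb(y^m,u_m,z),\qquad y^m=\sum_{k\text{ small for }m,n}u^k .
\]
Placing the derivative on the lower shell and using Bernstein's inequality, we have for $y\in X$, $w\in X_m$ and $z'\in X_n$
\begin{equation}\label{tri}
|b(y,w,z')|\lesssim K_\ell|y||w|\,\|z'\|_{L^\infty}.
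\end{equation}

For $m=n$, antisymmetry gives $b(y^n,u_n,z)=b(y^n,v,z)$. Smallness gives $h_nK_n^2|y^n|^2\le\gamma_n$. By \eqref{tri} and \eqref{flat},
\[
2|b(y^n,v,z)|\lesssim(\gamma_n/h_n)^{1/2}|v|\,\|z\|_n .
\]
This term is therefore at most $c_1\gamma_n|v|^2+C\|z\|_n^2/h_n$, and its first part is absorbed by \eqref{A1}.

For $m\ne n$, write $y^m=\sum_{i=0}^{i_n}y_i$. Here $y_i$ contains the modes with $2^{i-1}<|k|_\infty\le2^i$ when $i<i_n$, and $y_{i_n}$ contains the rest. Only wavevectors within $2^i$ of the complement of $S_n$ can be moved out of $S_n$ by $y_i$ when $i<i_n$. So $b(y_i,u_m,z)=b(y_i,u_m,P_{n,i}z)$ for every $i$. On the support of $y_i$ we have $2^i/K_n\lesssim s_{kn}$. By \eqref{tri}, \eqref{flat} and the Cauchy-Schwarz inequality over the $O(n)$ values of $i$,
\[
|b(y^m,u_m,z)|\lesssim K_\ell|u_m|\,\|z\|_n\sum_i(2^i/K_n)^{1/2}|y_i|\lesssim\sqrt n\,\|z\|_n\Theta_{mn}^{1/2}.
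\]
Together with \eqref{A1}, this proves \eqref{shell}. \qed

\end{document}
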